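\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[hmargin=1.2in,vmargin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cyl}{\mathscr C}
\newcommand{\fv}{\mathfrak v}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Cum}{Cum}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Real}{Re}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
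\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\title[Ergodicity for the Hartree equation on the line]{Ergodicity and weak mixing of the Gibbs measure for the Hartree equation on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the defocusing Hartree equation on the real line, with a smooth finite-range interaction of arbitrary strength and data drawn from the infinite-volume Gibbs measure. We prove that the deterministic flow is ergodic and weakly mixing. More precisely, the spectral measures of centred cylindrical observables are uniformly H\"older continuous, so that time averages converge to Gibbs averages at a polynomial rate. No noise, smallness or integrability is used. The main step is a positive commutator estimate for the nonlinear Liouville operator, proved by stochastic localization. It replaces finite speed of propagation and allows us to compare the flow with its small Galilean boosts.
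\end{abstract}
\maketitle

\section{Introduction}

Gibbs measures are known to be invariant under many nonlinear Schr\"odinger (NLS) flows. Invariance does not say whether a single solution, observed for a long time, reproduces the Gibbs statistics. This question of ergodicity goes back to Lebowitz, Rose and Speer \cite{LRS}. Ammari, Rout and Sohinger \cite{ARS} name it as a main motivation for their work on NLS and Hartree equations. They divide it into two steps: identifying the equilibrium states, and developing their ergodic theory. They carry out the first step on the torus by means of the Kubo--Martin--Schwinger (KMS) condition.

In this paper we carry out the second step, in the thermodynamic limit, for the Hartree equation
\begin{equation}\label{Hartree}
\ii\partial_tu+(\partial_x^2-1)u=(V*|u|^2)\,u\,,\qquad x\in\R\,.
\end{equation}

\subsection{Gibbs measures}
Invariance of Gibbs measures for the NLS was proved by Bourgain on the circle \cite{Bou94} and, for the cubic equation, on the line \cite{Bou00}. Bringmann and Staffilani \cite{BS} extended the latter result to powers up to five. On the line, typical data are rough and do not decay, so every region contains waves of arbitrarily large speed. The stability estimates of \cite{Bou00,BS} lose a power of the spatial scale at each time step. They are therefore far from giving a polynomial light cone.

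\subsection{The ergodic problem}
Convergence to equilibrium has been studied for Schr\"odinger equations coupled to a heat bath; see for instance \cite{LMW}. Without noise, the closest result known to us is the recent theorem of Zhang and Liu \cite{ZL} that white noise is mixing for the KdV flow on the line, as conjectured in \cite{KMV}. Its proof rests on the Lax operator. We refer to \cite{ZL} also for an account of McKean's earlier approach to the sinh-Gordon equation. For general extended systems, Doyon \cite{Doy} proved ergodicity along almost every space-time ray; the relation of this to boosted states is noted in \cite{Amp}. Such results do not reach a prescribed direction, such as the time axis.

Our main results are Theorem \ref{thm_main} and Corollary \ref{cor_main}. We know of no earlier proof in the literature that the Gibbs measure of a non-integrable, translation-invariant nonlinear Schr\"odinger equation is ergodic under its Hamiltonian flow.

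\section{Setting and results}
\subsection{General setting}
\subsubsection*{Notation}
We regard $\cH=L^2(\R;\mathbb C)$ as a real Hilbert space, with inner product $(e,e')=\Real\int e\,\overline{e'}$ and norm $\|\cdot\|$. Tensors carry the Hilbert--Schmidt norm unless they are called operators. For a Hilbert-space-valued random variable we write $\|Y\|_q=(\E\|Y\|^q)^{1/q}$. The $\cH$-gradient in $u$ is $D$. We set $H_0=1-\partial_x^2$ and $\sym T=(T+T^*)/2$. We fix a sufficiently small absolute constant $\eps>0$. Implicit constants may depend on $V$ and $\eps$.

\subsubsection*{The Gibbs measure}
\begin{assumption}\label{ass}
$V=\theta*\theta$, where $\theta\in C_c^\infty(\R)$ is even and nonnegative.
\end{assumption}
No size condition is imposed. By rescaling, our results therefore hold at every temperature and for every positive mass in $H_0$. We put
\[
\theta_x=\theta(\cdot-x)\,,\qquad \rho_x=(u,\theta_xu)\,,\qquad W=V*|u|^2=\int\rho_x\theta_x\,dx\,.
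\]
The Hamiltonian is $\frac12(u,H_0u)+\frac14\int\rho_x^2\,dx$, and its second term is convex. Let $\mu_n$ be its Gibbs measure on the circle of length $n$, viewed as a measure on periodic functions. Throughout, $\mu$ is any weak limit point of $(\mu_n)$ on $C(\R)$, and $u$ has law $\mu$.

\begin{lemma}[Properties of the Gibbs measure]\label{lem_mu}
The sequence $(\mu_n)$ is tight, and the following claims hold.
\begin{itemize}
\item[(i)] $\mu$ is invariant under translations, constant phase rotations and conjugation. We have $\E\,\ee^{(e,u)}\le\exp(\frac12\|e\|_{H^{-1}}^2)$. The variable $\Lambda=\sup_x(1+|x|)^{-\eps}(1+\|u\|_{H^{1/3}(x,x+1)})$ has all moments.
\item[(ii)] $\E(DG,e)=\E[G\,(H_0u+Wu,e)]$ for Schwartz $e$ and smooth cylindrical $G$.
\item[(iii)] Let $b\ge0$ and $e$ be Schwartz functions. Under the probability measure proportional to $\ee^{(e,u)-(u,bu)/2}\mu$ we have, for $q\geq2$ and with $C_2=1$,
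\begin{equation}\label{Poincare}
\|G-\E G\|_q\le C_q\|(b+H_0)^{-1/2}DG\|_q\,.
\end{equation}
\item[(iv)] For real $\varphi\in C_c^\infty$, the current $j_\varphi=\int\varphi'\,\mathrm{Im}(\bar u\,\partial_xu)$ exists in every $L^q(\mu)$ as a limit of mollifications, and $Dj_\varphi=-\ii(2\partial_x(\varphi'u)-\varphi''u)$. If $\|\varphi'\|_{H^1}\le c_q$, the law of $\ee^{\ii\varphi}u$ has a density $\varpi_\varphi$ with respect to $\mu$, and
\begin{equation}\label{density}
\varpi_\varphi=\exp\bigl(j_\varphi-\tfrac12\|\varphi'u\|^2\bigr)\,,\qquad\|\varpi_\varphi-1\|_q\lesssim_q\|\varphi'\|_{H^1}\,.
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
We use the following standard fact \cite{BL,AiSt}. If a probability density $\ee^{-U}$ on $\R^d$ satisfies $U''\ge T>0$, then $\|G-\E G\|_q\le C_q\|T^{-1/2}\nabla G\|_q$ with $C_2=1$, and centred linear functionals are subgaussian with covariance $T^{-1}$. Applied to Galerkin truncations, it gives (i) and (iii) for $\mu_n$, uniformly in $n$. It also gives tightness, and the convergence of the mollified currents, which are centred by conjugation symmetry. On the circle, (ii) is Gaussian integration by parts and the formula for $\varpi_\varphi$ is Girsanov's theorem. We have $\varpi_\varphi^q=\varpi_{2q\varphi}^{1/2}\exp((q^2-q/2)\|\varphi'u\|^2)$. Hence the Cauchy--Schwarz inequality, Jensen's inequality and (i) bound the moments of $\varpi_\varphi$. Together with $\|j_\varphi\|_q\lesssim_q\|\varphi'\|_{H^1}$, this gives \eqref{density}. All claims pass to the limit by uniform integrability.
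\end{proof}

\subsubsection*{The Liouville operator}
Let $\cyl$ consist of the functions $\phi((u,e_1),\dots,(u,e_k))$ with $\phi\in C_b^\infty(\R^k)$ and Schwartz $e_j$. On $\cyl$ we define
\[
\cL G=(DG,-\ii(H_0u+Wu))\,.
\]
Lemma \ref{lem_mu} (ii) gives the KMS identity $\E[G'\cL G]=\E(DG,-\ii DG')$. Thus $\cL$ is skew-symmetric in $L^2(\mu)$. We denote its closure by $\cL$ as well. By mollification, $\cL\rho_x=2j_x$, where $j_x=j_{\theta_x}$.

\subsection{Main results}
The first result constructs the dynamics, in the spirit of \cite{Bou00,MPP}.

\begin{theorem}[The invariant flow]\label{thm_flow}
The operator $\cL$ is skew-adjoint. There is a $\mu$-preserving flow $\Phi_t$ such that $\ee^{t\cL}G=G\circ\Phi_t$ and such that $t\mapsto\Phi_tu$ solves \eqref{Hartree} almost surely. Every random solution in $C(\R;L^2_{\rm loc})$ whose law at each time is $\mu$ satisfies $u(t)=\Phi_tu(0)$ almost surely.
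\end{theorem}

For $g\in L^2(\mu)$, let $\varsigma_g$ be the spectral measure of $g-\E g$ for $-\ii\cL$.

\begin{theorem}[Spectral measures are H\"older continuous]\label{thm_main}
There is an absolute constant $c>0$ such that, under Assumption \ref{ass}, for all $g\in\cyl$, $\lambda\in\R$ and $T\ge1$,
\[
\varsigma_g\bigl([\lambda-T^{-1},\lambda+T^{-1}]\bigr)\le C(g,V)\,T^{-c}\,.
\]
\end{theorem}

\begin{corollary}[Ergodicity and weak mixing]\label{cor_main}
The flow $(\Phi_t,\mu)$ is weakly mixing, and hence ergodic. Moreover, the following claims hold.
\begin{itemize}
\item[(i)] For $g\in\cyl$, $g'\in L^2(\mu)$ and $T\geq 1$,
\[
\Bigl\|\frac1T\int_0^Tg\circ\Phi_t\,dt-\E g\Bigr\|_2^2\lesssim_gT^{-c},\qquad
\frac1T\int_0^T\bigl|\E[g'\,g\circ\Phi_t]-\E g'\,\E g\bigr|^2dt\lesssim_gT^{-c}\|g'\|_2^2\,.
\]
\item[(ii)] For every probability measure $\mu'\ll\mu$ and every bounded measurable $G$, the mean of $|\int G\circ\Phi_t\,d\mu'-\E G|$ over $t\in[0,T]$ tends to zero as $T\to\infty$.
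\item[(iii)] If $f\in L^2(\mu)$ solves the stationary Liouville equation, that is, $\E[f\cL G]=0$ for all $G\in\cyl$, then $f$ is constant.
\end{itemize}
\end{corollary}

\begin{remark}
We do not prove strong mixing. The argument uses the smoothness of $V$ and the fact that fast waves escape to infinity. It does not cover local nonlinearities or a fixed torus.
\end{remark}

\subsection{Strategy of proofs}
Boosting the field by a velocity $v$ in a region of size $R$ changes $\mu$ very little if $v^2R\ll1$. This is the entropy count behind the Mermin--Wagner theorem \cite{MW}. On the other hand, the boost adds $2v$ times the generator of translations to $\cL$. An almost conserved observable is thus almost orthogonal to its own boosts, provided that it can be localized to the region at the cost of a flux much smaller than $v$. Waves of speed at most $K$ carry a flux $K/R$. This is acceptable for $K\ll R^{1/2}$, and the difficulty is to control all faster waves.

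We localize an observable $f$ by conditioning it on a noisy observation of $u$ whose precision decays in space. This is a form of Eldan's stochastic localization \cite{Eld}. The covariance $\xi$ of $f$ with the observed field plays the role of a one-particle wave function, and we prove a Mourre estimate \cite{Mou} for it. (For positive commutators with quantum Liouvilleans, see \cite{Mer}.) The linear flow produces a positive term $\cV$, which is a variance of velocities, as in the log-convexity estimates of \cite{EKPV}. After two corrections, $\cV$ absorbs the nonlinearity. The estimate is static, and we never compare two trajectories over long times.

\subsection{Structure of paper}
Section \ref{sec_obs} develops the calculus of the observation. Section \ref{sec_flux} proves the flux estimate. Section \ref{sec_boost} proves Theorem \ref{thm_main} and Corollary \ref{cor_main}. Appendix \ref{app_flow} proves Theorem \ref{thm_flow}, independently of these sections. Appendix \ref{app_op} contains deterministic operator bounds.

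\section{Conditioning the Gibbs measure on a noisy observation}\label{sec_obs}

\subsection{The observation}
For $0<\kappa\le1/10$ and $r\ge0$, let
\[
\beta=\beta_r(x)=\ee^r\sech(\kappa x)\,,\qquad\sigma=1/\beta\,,\qquad y_r=\beta_ru+\ee^{-r}\mathsf B(\ee^{2r})\,.
\]
Here $\mathsf B$ is a cylindrical Brownian motion on $\cH$, independent of $u$. Thus $y=y_r$ is $\beta u$ plus a white noise, and it reveals $u$ accurately for $|x|$ below $r/\kappa$. We write $\E_r$ for the conditional expectation given the observations up to $r$. For functions of $u$ it equals
\[
\av G=p(y)^{-1}\int G\,\ee^{(y,\beta u)-\|\beta u\|^2/2}\,d\mu\,,
\]
where $p$ is the density of the law of $y$ with respect to white noise measure $\gamma$. By Jensen's inequality, $p$ is bounded below and lies in $L^q(\gamma)$ for some $q>1$. Hence having all moments means the same under $\gamma$ and under $p\gamma$. Approximating $y$ by finite sums shows that $\av\cdot$ satisfies \eqref{Poincare} with $b=\beta^2$.

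We write $\tilde G=G-\av G$, $\Cov(G,G')=\av{\tilde G\otimes\tilde G'}$ and $\Cum(G,G',G'')=\av{\tilde G\otimes\tilde G'\otimes\tilde G''}$. Let $\nabla$ be the Malliavin derivative in $y$, and put
\[
m=\av{\beta u}=\nabla\log p\,,\qquad z=\beta u-m\,,\qquad\Sigma=\av{z\otimes z}=\nabla m\,,\qquad N=\beta Wu\,.
\]
Then $\nabla\av G=\Cov(G,z)$ and $\nabla\Cov(G,G')=\Cum(G,G',z)$. With $\cG=\beta(\beta^2+H_0)^{-1}$ and $\Sigma_0=\cG\beta$, Lemma \ref{lem_mu} (ii)--(iii) give
\begin{equation}\label{IBP}
\Cov(G,z)=\cG\av{DG}-\cG\sigma\Cov(G,N)\,,\qquad0\le\Sigma\le\Sigma_0\le1\,.
\end{equation}
The adjoint of $\nabla$ under $p\gamma$ is $\delta Y=(Y,y-m)-\tr\nabla Y$. It satisfies
\begin{equation}\label{Skorokhod}
\|\delta Y\|_2^2=\E\bigl[(Y,(1-\Sigma)Y)+\tr(\nabla Y)^2\bigr]\le\|Y\|_2^2+\|\nabla Y\|_2^2\,.
\end{equation}
Given an observable $f$, we set
\[
h=\av f\,,\qquad\xi=\nabla h=\Cov(f,z)\,,\qquad Z=\nabla^2h=\av{\tilde f\,z\otimes z}\,.
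\]
By \eqref{IBP}, $\|\xi\|^2+\|\sigma\xi\|_{H^1}^2\le\av{\tilde f^2}$.

In terms of the innovation Brownian motion $B$, the filtering equations read $dy=(2m-y)\,dr+\sqrt2\,dB$ and $d\av G=\sqrt2(\nabla\av G,dB)$. By It\^o's formula,
\begin{equation}\label{Ito}
\begin{gathered}
d\Cov(f,G)=\sqrt2(\nabla\Cov(f,G),dB)-2(\xi,\Cov(G,z))\,dr\,,\\
d\xi=\sqrt2Z\,dB+(1-2\Sigma)\xi\,dr\,,\qquad2\int_0^\infty\|\xi_r\|_2^2\,dr\le\|f\|_2^2\,.
\end{gathered}
\end{equation}
For $s\ge r$, let $J_s$ solve $\partial_sJ_s=-2(1-\Sigma_s)J_s$ with $J_r=1$. It is a contraction. We have
\begin{equation}\label{Jac}
\nabla\E_r\phi(y_s)=\ee^{s-r}\E_r[J_s^*\nabla\phi(y_s)]=\ee^{r-s}\E_r\nabla\phi(y_s)+\E_r[\phi(y_s)z_r]\,.
\end{equation}
The first formula follows by differentiating the equation for $y$, whose drift is Lipschitz along $\cH$. The second holds because $y_s-\ee^{r-s}y_r$ is a function of $u$ and of noise independent of $(u,y_r)$.

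\subsection{Cumulant bounds}
Define the Hilbert norm $\|e\|_\cE^2=\|e\|^2+\|\sigma^{1-\eps}e\|^2_{H^{1-\eps}}$. We say that a map $\Gamma(u)$ with values in a Hilbert space $\mathcal K$ has \emph{slope} $l(u)$ if $\|D\Gamma[\sigma e]\|_{\mathcal K}\le l\|e\|_\cE$. For example, $N$ has slope $C\Lambda^2((1+r)/\kappa)^{2\eps}$.

\begin{lemma}\label{lem_cum}
Let $\mathfrak m_r^2=\int_r^\infty\ee^{-\eps(s-r)}\E_r\|\xi_s\|^2ds$, and let $\Gamma,\Gamma'$ have slopes $l,l'$. For $k\ge0$ and scalar $G$,
\begin{gather*}
\|\nabla^{k+1}h\|_{\cE^{\otimes(k+1)}}\lesssim_k\mathfrak m_r\,,\qquad
\|\nabla^k\Cov(f,\Gamma)\|_{\mathcal K\otimes\cE^{\otimes k}}\lesssim_k\av{l^4}^{1/4}\mathfrak m_r\,,\\
\|\Cov(G,\Gamma)\|\lesssim\av{l^2}^{1/2}\av{\tilde G^2}^{1/2},\qquad
\|\Cum(G,\Gamma,\Gamma')\|\lesssim\av{l^4}^{1/4}\av{l'^4}^{1/4}\av{\tilde G^2}^{1/2}.
\end{gather*}
\end{lemma}
\begin{proof}
By interpolation, $\|e\|_\cE^2\lesssim\ee^{-2\eps(s-r)}(\ee^{2(s-r)}\|e\|^2+\|\sigma_re\|^2_{H^1})$. Let $G$ be scalar with slope $l_G$. By \eqref{Poincare} at the parameter $s$, we get $\E_r\|\Cov_s(G,z_s)\|^2\lesssim\ee^{-2\eps(s-r)}\av{l_G^2}$. Hence \eqref{Ito} gives
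\begin{equation}\label{covrep}
\Cov(f,G)=2\int_r^\infty\E_r(\xi_s,\Cov_s(G,z_s))\,ds\,,\qquad|\Cov(f,G)|\lesssim\mathfrak m_r\av{l_G^2}^{1/2}.
\end{equation}
Let $\av\cdot_e$ be the tilt of $\av\cdot$ by the density $\pi_e=\ee^{(e,z)}/\av{\ee^{(e,z)}}$. Let $P_k$ and $P_k^\Gamma$ be the $k$-th derivatives at $e=0$ of $\pi_e$ and $(\Gamma-\av\Gamma_e)\pi_e$. Then $\nabla^kh=\av{fP_k}$ and $\nabla^k\Cov(f,\Gamma)=\av{fP_k^\Gamma}$. Apart from $P_0=1$, these functions are centred. Their derivatives in the direction $\sigma e$ are the symmetrizations of $k\,e\otimes P_{k-1}$ and of $D\Gamma[\sigma e]\otimes P_k+k\,e\otimes P_{k-1}^\Gamma$.

Pair them with a finite-rank tensor of dual norm one. By induction, \eqref{Poincare} and Minkowski's inequality, the first pairing and its slope are $O(1)$ in every $L^q$. In the same way, the second pairing and its slope are $O(\av{l^4}^{1/4})$ in $L^2$. Now \eqref{covrep} gives the first line. For the second line, apply \eqref{Poincare} to $(\Gamma,e)$ and to $(\tilde\Gamma,T\tilde\Gamma')$ with $T$ Hilbert--Schmidt.
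\end{proof}

\subsection{The dynamics of the observation}
Let $\zeta=\tanh(\kappa x)$ and
\[
A=-\tfrac\ii2(\zeta\partial_x+\partial_x\zeta)\,,\qquad P=H_0-\kappa^2\zeta^2\,.
\]
The self-adjoint operator $A$ measures outward momentum. Since $\beta H_0\sigma=P-2\ii\kappa A$, the velocity of $\beta u$ is
\begin{equation}\label{nu}
\nu=\cL(\beta u)=-(\ii P+2\kappa A)\beta u-\ii N\,.
\end{equation}
For $\Psi(u,y)$ cylindrical in both variables, the identity $\E\cL G=0$ at fixed noise gives
\begin{equation}\label{stat}
\E[\cL_u\Psi+(\nu,\nabla\Psi)]=0\,.
\end{equation}
This extends to polynomials in $\beta u$, in elements of $\cyl$ and in $C_b^\infty$ functions of the $\rho_x$, with coefficients that are smooth Wiener functionals of $y$, provided that $\nabla\Psi$ has all moments in $H^2$. Indeed, one conditions the coefficients under $\gamma$ on finitely many Meyer wavelet coordinates. The wavelet projections converge strongly in every $H^\alpha$, and $\nu$ has all moments in $H^{-2}$.

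Lemma \ref{lem_mu} (ii) gives $\av\nu=-\ii\beta^2(y-m)\in H^{-1}$. Also $\Cov(f,\nu)\in H^{-1}$, since $\xi\in H^1$. By the same approximation, identities for $\E(\av{f\nu},\nabla\psi)$ extend from cylindrical $\psi(y)$ to all $\psi$ such that $\psi$ and $\|\nabla\psi\|_{H^1}$ have all moments.

\section{Fast waves carry little flux}\label{sec_flux}

From now on $R$ is large and
\[
\kappa=R^{-1/200}\,,\qquad K\ge K_0:=\kappa^{1/8}R^{1/2}\,,\qquad\text{so that }\kappa\ge K^{-1/64}\,.
\]
Let $M(a)=\tanh^3(a/K)+K^{-2}\tanh(a/K)$, and define
\[
\omega=\tanh(A/K)\,,\qquad X_1=\omega^2+K^{-2}\,,\qquad X=M(A)=\omega X_1\,,\qquad F_K(r)=\E(\xi_r,AX\xi_r)\ge0\,.
\]
For complex $f$, quadratic quantities are summed over the real and imaginary parts of $f$.

\begin{proposition}[Flux estimate]\label{prop_flux}
Let $f\in\mathrm{Dom}(\cL)$ with $|f|\le1$. For $\lambda\in\R$ and $K_0\le K\le R^{10}$,
\[
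\frac1R\int_{\kappa R}^{2\kappa R}F_K(r)\,dr\lesssim\frac{\kappa^{1/4}}K+\|(\cL-\ii\lambda)f\|_2\,.
\]
\end{proposition}

\subsection{Preliminary bounds}
Until Section \ref{sec_int}, $f\in\cyl$ is real, $|f|\le2$, and the test functions in $f$ have compact support.

Let $A_1,A_2$ denote left and right multiplication by $A$ on Hilbert--Schmidt operators. Define
\[
\Omega=(M(A_1)-M(A_2))(A_1-A_2)\ge0\,,\qquad\Omega_0=\min(1,\Omega/K)\,,
\]
and $\cV=\E(Z,\Omega Z)$, $\cV_0=\E(Z,\Omega_0Z)$. With $\ell=100\log K$, our error terms are measured by
\[
\vartheta(r)^2=K^{-10}+\int_r^\infty\ee^{-\eps(s-r-\ell)_+}\|\xi_s\|_2^2\,ds\,,\qquad\fv(r)^2=\cV_0(r)+\int_r^{r+\ell}\cV_0(s)\,ds\,.
\]
Thus $\|\mathfrak m_s\|_2\le\vartheta(r)$ for $r\le s\le r+\ell$. Let $\chi(x)=\chi_*(\kappa|x|-r-20\log K)$, where $\chi_*$ is smooth, equals $1$ on $(-\infty,0]$ and vanishes on $[1,\infty)$. Let $I$ be the support of $\chi$. On $I$ we have $\sigma\lesssim K^{20}$. Norms of families indexed by $x$ include the $L^2(I,dx)$ norm. A family $(c_x)$ in $\cH$ is identified with the operator $g\mapsto\int_Ig(x)c_x\,dx$.

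We write $U\preceq U'$ if $U\le CK^{C\eps}U'+CK^{-20}$ for $r\le K^3$, with an absolute constant in the exponent. For the norm of a random operator, this is required of every moment. By truncation at height $K^\eps$, such an operator bound can be multiplied with an $L^2$ bound on any vector whose moments are $O(K^C)$. For $r>K^3$, the same proofs bound all error terms by $(1+r)^C$. They also show that the parts $s>r+\ell$ of the $s$-integrals below are $O(K^{-20})$. Indeed, by \eqref{Poincare} and the second formula in \eqref{Jac}, these integrands are at most $K^{21}(1+s)^{C\eps}\ee^{r-s}$.

We use the families
\begin{gather*}
w_x=\Cov(f,\rho_x)\,,\qquad c_x=\Cov(\rho_x,z)\,,\qquad\hat c_x=\beta(x)c_x\,,\\
b_x=\sigma(x)\theta_xm\,,\qquad k_x=\Cov(j_x,z)\,,\qquad d_x=\Cov(\tau(\rho_x),z)\,.
\end{gather*}
Here $\tau$ is smooth, $\tau(a)=a$ on $[0,K^\eps]$, $|\tau|\le2K^\eps$ and $|\tau'|\le1$. The map $((1+\beta(x))\rho_x)_{x\in I}$ has slope $CK^{C\eps}\Lambda$. Hence Lemma \ref{lem_cum} gives
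\begin{equation}\label{wbound}
\bigl\|\,\|(1+\beta(x))\nabla^nw_x\|_{\cE^{\otimes n}}\bigr\|_2\preceq\vartheta\,,\qquad0\le n\le3\,.
\end{equation}

\begin{lemma}\label{lem_coef}
The following operator bounds hold at every parameter $s\in[r,r+\ell]$.
\begin{itemize}
\item[(i)] $\|\Sigma-\Sigma_0\|_{L^2\to H^2}\preceq1$, \ $\|[A,\Sigma]\|\preceq1$, \ $\|[\omega,\Sigma]\|\preceq1/K$ and $\|[X,\Sigma]\|\preceq\kappa/K$. The last two bounds also hold with $J_s^*$ in place of $\Sigma$.
\item[(ii)] As operators on $L^2(I)$, the following have norm $\preceq1$: $b$ and $\hat c$ into $H^{1/3}$; $c$ and $k\,(1+\beta)^{-1}$ into $H^{4/3}$; $d$ into $H^1$; and $k$ into $L^2$.
\item[(iii)] For $\|e\|\le1$, we have $\|(\nabla\hat c)e\|_{L^2(I;H^1)}\preceq1$ and $\|(\nabla c)Xe\|\preceq K^{-2}$. Moreover $[X,\nabla\hat c]e=\omega e'+e''$ with $\|e'\|\preceq1/K$ and $\|e''\|\preceq\kappa/K$.
\end{itemize}
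\end{lemma}
\begin{proof}
We use \eqref{IBP} and Lemma \ref{lem_op}. By Lemma \ref{lem_cum}, the second term in \eqref{IBP} has $H^2$ norm $\preceq\av{\tilde G^2}^{1/2}$. Taking $G=(z,e)$ proves (i) for $\Sigma$. Duhamel's formula then gives it for $J_s$.

For (ii), the bound on $b$ is immediate from the definition of $\Lambda$. For the others, take $G=\int g(x)G_x\,dx$ with $G_x=\beta(x)\rho_x$, $\rho_x$, $j_x$ or $\tau(\rho_x)$. In each case $\av{\tilde G^2}^{1/2}\preceq\|g\|$ by \eqref{Poincare}. In the four cases respectively,
\[
\|\sigma\av{DG}\|_{H^{1/3}}\,,\qquad\|\av{DG}\|_{H^{1/3}}\,,\qquad\|\av{DG}\|_{H^{-2/3}}\,,\qquad\|\av{DG}\|
\]
are $\preceq\|g\|$. In the third case also $\|\beta\av{DG}\|_{H^{-2/3}}\preceq\|\beta g\|$. Lemma \ref{lem_op} (i) gives (ii).

For (iii), apply \eqref{IBP} to $G=\tilde\rho_x\,(z,e)$. Since $\nabla c_x$ is symmetric, we obtain
\begin{align*}
(\nabla c_x)e&=2\cG\theta_x\sigma\Sigma e-\cG\sigma\Cum(N,\rho_x,(z,e))\\
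&=2\Sigma\sigma\theta_x\cG^*e-\Cum(z,\rho_x,(N,\sigma\cG^*e))\,.
\end{align*}
The first formula and Lemma \ref{lem_cum} give the $H^1$ bound. Hence $X(\nabla\hat c)e=\omega X_1(\nabla\hat c)e$ has the required form. The second formula and $\|\sigma\cG^*X\|\lesssim K^{-2}$ give the bound on $(\nabla c)Xe$. They also show that $(\nabla\hat c_x)Xe=2\Sigma\beta(x)\sigma\theta_x\cG^*\omega X_1e$ up to an error $\preceq K^{-2}$. We move $\omega$ to the left, using $\|[\cG^*,\omega]\|\lesssim\kappa/K$, $\|\cG^*X_1\|\lesssim1/K$ and (i).
\end{proof}

\begin{lemma}[What the variance controls]\label{lem_var}
We have $[X,Z]=\omega Y_1+Y_2\,\omega+K^{-1}Y_3$ with $\|Y_j\|_2^2\lesssim\cV_0$. Moreover,
\begin{gather}
\|\omega Z(1+|A|)^{-1/3}\|_2\lesssim K^{-1/8}\|Z\|_2+K^{1/4}\cV_0^{1/2}\,,\label{sector}\\
\bigl\||A|^{1/2}Z\sech(A/K)\bigr\|_2^2\lesssim\cV+K\|Z\|_2^2\,.\label{sector2}
\end{gather}
\end{lemma}
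\begin{proof}
These are inequalities between functions of the spectral values $a_1,a_2$ of $A_1,A_2$. Let $\omega_j=\tanh(a_j/K)$. The divided difference of $M$ is $\lesssim(\omega_1^2+\omega_2^2+K^{-2})/K$. Hence $|M(a_1)-M(a_2)|\lesssim(|\omega_1|+|\omega_2|+K^{-1})\Omega_0^{1/2}$, which is the first claim. Next, $|\omega_1|(1+|a_2|)^{-1/3}\le K^{-1/8}$ unless $|a_1|\ge K^{7/8}$ and $|a_2|\le K^{3/4}$. In the latter case $\Omega_0\gtrsim K^{-1/2}$. Finally, $|a_1|\sech^2(a_2/K)\lesssim K$ if $|a_1|\le2|a_2|+2K$. Otherwise $|a_1-a_2|\ge|a_1|/2$ and $|M(a_1)-M(a_2)|\gtrsim\sech^2(a_2/K)$.
\end{proof}

\subsection{The positive commutator}

\begin{proposition}\label{prop_diff}
There is a random symmetric operator $\bar Y$, independent of $f$ and of norm at most $2$, such that
\begin{equation}\label{diffineq}
-\kappa F_K'+\tfrac\kappa2\cV\le\tfrac12Q'-\E(\Cov(\cL f,z),\bar Y\xi)+\mathrm{Err}\,,
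\end{equation}
where the functions $\mathrm{Err}\ge0$ and $Q$ satisfy
\begin{equation}\label{errs}
\mathrm{Err}\preceq K^{31/32}\fv^2+\frac\kappa K\vartheta^2\,,\qquad
|Q|\preceq K^{-1/3}\vartheta\Bigl(K^{-4}+\frac1K\int_r^{r+\ell}F_K\Bigr)^{1/2}.
\end{equation}
For $r>K^3$, both are $O((1+r)^C)$.
\end{proposition}

\begin{proof}
We call a term \emph{admissible} if it obeys the bound for $\mathrm{Err}$. By Young's inequality, $K^{-1/32}\vartheta\fv$ is admissible.

\medskip\noindent\textbf{Step 1: The basic identity.}
Let $\phi_1(a)=3a^{-1}\tanh^2a\,\sech a$ and $\phi_2=\sech$. Our first correction is
\[
S(u)=\int\chi(x)\tau(\rho_x)S_x\,dx\,,\qquad S_x=\frac1{2K^2}\sym\bigl(\phi_1(A/K)\,\zeta^2\theta_x\,\phi_2(A/K)\bigr)\,.
\]
Put $\bar S=\av S$ and $\bar Y=X+\bar S$. We have $\bar S=\sech(A/K)S'\sech(A/K)$ with the deterministic bound $\|S'\|\lesssim K^{\eps-2}$. Also $\int\|S_xe\|^2dx\lesssim K^{-4}\|e\|^2$.

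We apply \eqref{stat} to $\Psi=(\tilde fz-\xi,\bar Y\xi)+\frac12(\xi,(X+S)\xi)$. This is allowed: by \eqref{IBP}, the vectors $\xi,d_x$ and the ranges of $\Sigma,Z$ lie in $H^2$, and $X,S_x$ preserve $H^2$. Under $\cL_u+(\nu,\nabla)$, the derivatives of $\tilde f,z,\xi$ are $\cL f-(\nu,\xi)$, $(1-\Sigma)\nu$, $Z\nu$. Therefore
\begin{equation}\label{basic}
0=\E\bigl[(\Cov(\cL f,z),\bar Y\xi)+(\nu,\Xi[X]+\Xi[\bar S]+\Xi')+\tfrac12(\xi,(\cL S)\xi)\bigr]\,,
\end{equation}
where
\begin{align*}
\Xi[Y]&=\tilde f(1-\Sigma)Y\xi-(z,Y\xi)\xi+ZY(\tilde fz-\xi)\,,\\
\Xi'&=\int\chi(x)\bigl[(\tilde fz-\xi,S_x\xi)d_x+\widetilde{\tau(\rho_x)}\,ZS_x\xi\bigr]dx\,.
\end{align*}
These vectors are centred. We may thus replace the linear part of $\nu$ by $\nu_0=-(\ii P+2\kappa A)z$. For $Y=X$ or $Y=\bar S$, direct computation gives
\begin{equation}\label{linear}
\av{(\nu_0,\Xi[Y])}=\tfrac12(\xi,\ii[P,Y]\xi)-2\kappa\bigl[(A\xi,Y\xi)-2(A\xi,\Sigma Y\xi)+\tr(AZYZ)\bigr]\,.
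\end{equation}

\medskip\noindent\textbf{Step 2: The linear flow produces $\cV$.}
By \eqref{Ito}, $F_K'=2\E[(AX\xi,(1-2\Sigma)\xi)+\tr(ZAXZ)]$. Since $Z$ is symmetric, $2\tr(ZAXZ)-2\tr(AZXZ)=(Z,\Omega Z)$. Hence
\[
\E(\nu_0,\Xi[X])=-\kappa F_K'+\kappa\cV+\tfrac12\E(\xi,\ii[P,X]\xi)-4\kappa\E(X\xi,[A,\Sigma]\xi)\,.
\]
By Lemma \ref{lem_op} (v), the third term is at least $-C\kappa\vartheta^2/K$. In the fourth, $\Sigma_0$ contributes $-2\kappa\E(\xi,[X,[A,\Sigma_0]]\xi)$, which is admissible. So is the contribution of $\Sigma-\Sigma_0$. Indeed, this operator maps $L^2$ to $H^2$ and, by symmetry and interpolation, $H^{-1}$ to $H^1$. Thus $XA(\Sigma-\Sigma_0)$ and $X(\Sigma-\Sigma_0)A$ have norm $\preceq1/K$.

\medskip\noindent\textbf{Step 3: The terms containing $S$.}
We have $\|\cL S\|\preceq K^{-2}$ and
\[
\av{(\nu_0,\Xi')}=-4\kappa\int\chi\,(Ad_x,ZS_x\xi)\,dx\,,
\]
since the two terms containing $\ii P$ cancel. The average $\av{(\ii N,\Xi[\bar S]+\Xi')}$ is a sum of pairings of two of the tensors $\xi$, $Z$, $\Cov(f,N)$, $\nabla\Cov(f,N)$. Each pairing contains one factor $\bar S$ or $(S_x)$. The other factors are among the operators $\Sigma$, $d$, $\Cov(N,z)$, $\Cov(N,\tau(\rho))$, which have norm $\preceq1$. All these terms are therefore $\preceq K^{-2}\vartheta^2$.

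Consider \eqref{linear} with $Y=\bar S$. We have $\|A\bar S\|+\|A\Sigma\bar S\|\preceq1/K$. By \eqref{sector2}, the trace contributes at most $C\kappa K^{\eps-2}(\cV+K\vartheta^2)$. This is at most $\kappa\cV/2$ plus an admissible term.

It remains to compute $\ii[P,\bar S]$. Let $W_1=\int\chi\av{\tau(\rho_x)}\theta_x\,dx$, all of whose derivatives are $O(K^\eps)$. For $G=\zeta^2W_1/2$ we have
\[
\ii[P,G]=2\sym(A\,G'/\zeta)\,,\qquad G'/\zeta=\tfrac12\zeta W_1'+\kappa(1-\zeta^2)W_1\,.
\]
Also $K^{-2}A\,(\phi_1\phi_2)(A/K)=M'(A)+O(K^{-3})$. Lemma \ref{lem_op} (iii) and (v) now give
\[
\ii[P,\bar S]=\sym(M'(A)\zeta W_1')+O(\kappa K^{\eps-1})=[X,\ii W_1]+O(\kappa K^{\eps-1})\,.
\]
Since $\rho_x$ has all moments, removing $\tau$ costs $O(K^{-20})$. So, apart from the errors already listed, the terms containing $S$ in \eqref{basic} add up to
\begin{equation}\label{force}
\int\chi(x)\,\E\bigl[\av{\rho_x}(\ii\theta_x\xi,X\xi)\bigr]dx\,.
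\end{equation}

\medskip\noindent\textbf{Step 4: Rewriting the nonlinear term.}
The remaining term in \eqref{basic} is
\[
-\E(\ii N,\Xi[X])=-\int n_x\,dx\,,\qquad n_x=\E[\rho_x(\ii\theta_x\beta u,\Xi[X])]\,.
\]
Where $\chi\ne1$, the weight $\beta$ is $O(K^{-20})$ and decays exponentially. Since $\|\Xi[X]\|_2\lesssim1$, we may insert the factor $\chi(x)$.

Let $\cX_x=(\ii\theta_xy,\nabla)$ be the generator of the rotations $y\mapsto\ee^{\ii t\theta_x}y$, and put $q_x=\cX_xh$. Differentiating \eqref{density} gives
\begin{equation}\label{q}
\cX_x\log p=-\av{j_x}\,,\qquad q_x=\av{(Df,\ii\theta_xu)}-\Cov(f,j_x)\,.
\end{equation}
Commuting $\cX_x$ with $\nabla$, we obtain $\cX_x\xi=\nabla q_x+\ii\theta_x\xi$ and $\cX_xm=\ii\theta_xm-k_x$.

Now $\Xi[X]=\tilde fX\xi+\nabla\Psi_0$, where $\Psi_0=\tilde f(z,X\xi)-\frac12(\xi,X\xi)$. White noise is invariant under the rotations. At fixed $u$, we may therefore replace $(\ii\theta_x\beta u,\nabla\Psi_0)$ by $\cX_x\Psi_0$ under the expectation. This turns $(\ii\theta_x\beta u,\Xi[X])$ into
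\[
(\tilde fz-\xi,X\nabla q_x+[X,\ii\theta_x]\xi)+(\ii\theta_x\xi,X\xi)-q_x(z,X\xi)+\tilde f(k_x,X\xi)\,.
\]
We multiply by $\rho_x$ and average. Dropping the index $x$, we find
\begin{equation}\label{n1}
n=\E\bigl[(\nabla w,X\nabla q+[X,\ii\theta]\xi)+\av\rho(\ii\theta\xi,X\xi)-q(Xc,\xi)+w(Xk,\xi)\bigr]\,.
\end{equation}
In \eqref{basic}, the second term cancels \eqref{force}. The third is too large to be estimated directly, and it requires our second correction. By \eqref{covrep}, $w=2\int_r^\infty\E_r(c_s,\xi_s)\,ds$. We define
\[
w^X=2\int_r^\infty\E_r(Xc_s,\xi_s)\,ds\,,\qquad Q(r)=\int\chi\,\E[q_xw_x^X]\,dx\,,\qquad U=X\nabla w-\nabla w^X\,.
\]
The drift of $w^X$ is $-2(Xc,\xi)$. By \eqref{q} and \eqref{Ito}, the drift of $q$ is $2(k,\xi)$. Therefore
\begin{equation}\label{n2}
\tfrac12\partial_r\E[qw^X]=\E\bigl[(\nabla q,\nabla w^X)-q(Xc,\xi)+w^X(k,\xi)\bigr]\,.
\end{equation}
As $\ii\theta$ is skew and $Z$ is symmetric, we also have
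\begin{equation}\label{n3}
q=(\ii\theta m,\xi)-\delta(\ii\theta\xi)\,,\qquad\nabla q=Z\ii\theta m-\ii\theta\xi-\delta(\ii\theta Z)\,.
\end{equation}
In particular $\|\sigma q\|_2\preceq\vartheta$ by \eqref{Skorokhod}.

We subtract \eqref{n2} from \eqref{n1}, insert \eqref{n3}, and move $\delta$ onto $X\nabla w$. This gives
\[
n=\E[\av\rho(\ii\theta\xi,X\xi)]+\tfrac12\partial_r\E[qw^X]+\E[I_1+I_2+I_3]\,,
\]
where
\begin{gather*}
I_1=(Z\ii b_x,\beta(x)U)\,,\qquad I_2=-(\nabla w,\ii\theta X\xi)-(\nabla^2w,\ii\theta ZX)\,,\\
I_3=(\ii\theta\xi+\delta(\ii\theta Z),\nabla w^X)+w(Xk,\xi)-w^X(k,\xi)\,.
\end{gather*}
The part of $Q'$ containing $\partial_r\chi$ is admissible, because $\beta\lesssim K^{-20}$ on its support. It remains to bound $Q$ and to show that each $\bar I_j=|\int\chi\,\E I_j\,dx|$ is admissible.

\medskip\noindent\textbf{Step 5: Estimates for $Q$ and $I_3$.}
By Lemma \ref{lem_coef} (ii), $\|\omega\hat c\|\preceq K^{-1/3}$ as an operator. Thus $\|\beta w^X\|_2\preceq K^{-1/3}\int_r^{r+\ell}\|X_1\xi_s\|_2\,ds$. Since $X_1^2\lesssim AX/K+K^{-4}$, the bound for $Q$ follows.

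Likewise $\|Xc\|\preceq K^{-4/3}$ as an operator, and $\nabla(Xc,\xi)=ZXc+(\nabla c)X\xi$. Lemma \ref{lem_coef} (iii), the second formula in \eqref{Jac} and $\Sigma\le1$ give
\[
\|w^X\|_2+\|\nabla w^X\|_2\preceq K^{-4/3}\vartheta\,.
\]
With \eqref{Skorokhod}, \eqref{wbound} and the bounds on $k$, we conclude that $\bar I_3\preceq K^{-4/3}\vartheta^2$.

\medskip\noindent\textbf{Step 6: Estimate for $I_1$.}
We use the first formula in \eqref{Jac} and $\ee^{s-r}\beta_r=\beta_s$. With all integrands evaluated at $s$,
\begin{align}
\beta\nabla w&=2\int_r^\infty\E_r\bigl[J^*(Z\hat c+(\nabla\hat c)\xi)\bigr]ds\,,\label{rep1}\\
\beta U&=2\int_r^\infty\E_r\bigl[[X,J^*](Z\hat c+(\nabla\hat c)\xi)+J^*[X,Z]\hat c+J^*[X,\nabla\hat c]\xi\bigr]ds\,.\label{rep2}
\end{align}
In \eqref{rep2} we insert the decompositions from Lemma \ref{lem_var} and Lemma \ref{lem_coef} (iii). We then commute $\omega$ through $J^*$ and use $\|\omega\hat c\|\preceq K^{-1/3}$. The result is
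\[
\beta U=\omega U_1+U_2\,,\qquad\|U_1\|_2\preceq\fv+\vartheta/K\,,\qquad\|U_2\|_2\preceq K^{-1/3}\fv+\kappa\vartheta/K\,.
\]
Let $\mathfrak s=K^{-1/8}\vartheta+K^{1/4}\fv$. By \eqref{sector} and Lemma \ref{lem_coef} (ii), $\|\omega Z\ii b\|_2\preceq\mathfrak s$. Therefore
\[
\bar I_1\preceq\mathfrak s\,(\fv+\vartheta/K)+\vartheta\,(K^{-1/3}\fv+\kappa\vartheta/K)\,,
\]
which is admissible.

\medskip\noindent\textbf{Step 7: Estimate for $I_2$.}
In the same way, \eqref{rep1} gives $\|\beta(x)\omega\nabla w\|_2\preceq\mathfrak s$. By \eqref{Skorokhod}, every smooth Hilbert-space-valued $Y$ satisfies
\[
\|\nabla Y\|_2^2=\E(Y,\delta\nabla Y)\le\|Y\|_2(\|\nabla Y\|_2+\|\nabla^2Y\|_2)\,.
\]
Together with \eqref{wbound}, this yields
\begin{equation}\label{small}
\|\beta(x)\omega\nabla w\|_2+\|\beta(x)\omega\nabla^2w\|_2\preceq\mathfrak s':=K^{-1/16}\vartheta+K^{5/16}\fv\,.
\end{equation}
As $\nabla^2w$ is symmetric, $\omega$ may act here on either index.

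Write $ZX=XZ-[X,Z]$. By Lemma \ref{lem_op} (iv), the terms of $I_2$ containing $\theta X\xi$ and $\theta XZ$ contribute $\preceq\mathfrak s'\vartheta/K+\vartheta^2/K^2$. For the term containing $\theta[X,Z]$, we use Lemma \ref{lem_var} and split the integral in $x$.
\begin{itemize}
\item Where $\beta(x)\ge K^{-1/32}$, we move $\omega$ onto $\nabla^2w$ and use \eqref{small}. The contribution is $\preceq(K^{1/32}\mathfrak s'+\vartheta/K)\fv$.
\item Where $\beta(x)<K^{-1/32}$, we use the weight $\sigma^{1-\eps}$ in \eqref{wbound} on the support of $\theta_x$. The contribution is $\preceq K^{-1/32}\vartheta\fv$.
\end{itemize}
All these terms are admissible, and \eqref{diffineq} follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop_flux}}\label{sec_int}
By the definition of $\cL$ and truncation, $f$ is a limit in graph norm of cylindrical functions whose real and imaginary parts are as above. By Fatou's lemma, it suffices to treat these. Let
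\[
\mathcal F(L,K)=\frac\kappa L\int_0^\infty\ee^{-r/L}F_K(r)\,dr\,.
\]
For such $f$, \eqref{Poincare} and \eqref{IBP} give $\|\xi\|_2\lesssim_f\ee^{-r}$ and $\|A\xi\|_2\lesssim_{f,\kappa}1+r$. Hence $\mathcal F(L,K)\to0$ as $L\to\infty$, uniformly in $K$.

We add \eqref{diffineq} for the real and imaginary parts of $f$. Since $\bar Y$ is symmetric, we may replace $\cL f$ by $(\cL-\ii\lambda)f$ in the sum. Put $\xi'=\Cov((\cL-\ii\lambda)f,z)$.

Let $L'=4\kappa^{3/4}K^2$ and $\ell\le L\le L'/4$. We integrate the sum against $\psi(r)=\ee^{-r/L'}-\ee^{-r/L}$. The range $r>K^3$ is negligible. By \eqref{Ito}, $\int\psi\vartheta^2\lesssim\ell$. We have $\psi(r)\lesssim\psi(s)$ for $r\le s\le r+\ell$, and $\cV_0\le\cV/K$. So the term with $\fv$ in \eqref{errs} contributes at most $K^{C\eps-1/32}\int\psi\cV$, and it is absorbed by $\frac\kappa2\int\psi\cV$. By \eqref{errs} and Young's inequality,
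\[
\int|\psi'Q|\le K^{-1/4}\bigl(\mathcal F(L,K)+\mathcal F(L',K)\bigr)+C\kappa/K\,.
\]
Since $-\kappa\int\psi F_K'=\mathcal F(L,K)-\mathcal F(L',K)$, we obtain
\[
\mathcal F(L,K)\le(1+CK^{-1/4})\mathcal F(L',K)+C\kappa K^{C\eps-1}+C\int\psi\,\|\xi\|_2\|\xi'\|_2\,dr\,.
\]
Making the dependence of $M$ on $K$ explicit, we have $aM_K(a)\le(1+K^{-2})aM_{2K}(a)+CK$. Thus \eqref{Ito} gives
\[
\mathcal F(L',K)\le(1+K^{-2})\mathcal F(L',2K)+C\kappa^{1/4}/K\,.
\]
We iterate the step $(L,K)\mapsto(L',2K)$, starting from $L=\kappa R$. The product of the prefactors converges, and the successive weights $\psi$ sum to at most $1$. Since $K^{C\eps}\le\kappa^{-1/2}$ for $K\le R^{10}$, we conclude that $\mathcal F(\kappa R,K)\lesssim\kappa^{1/4}/K+\|(\cL-\ii\lambda)f\|_2$. \qed

\section{Spectral measures are H\"older continuous. Proof of Theorem \ref{thm_main}}\label{sec_boost}

We may assume that $T$ is large. Put $R=T^{1/20}$, $L=\kappa R$ and $a=\kappa^{-1/100}$. Constants may now depend on $g$. We write $\bar\E$ for the expectation averaged over $r\in[L,2L]$.

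\medskip\noindent\textbf{Step 1: Approximate eigenfunctions.}
Let $\mathcal T$ and $\mathcal R$ be the generators in $L^2(\mu)$ of translations and of phase rotations. Both groups commute with $\ee^{t\cL}$. With $g^x(u)=g(u(\cdot+x))$, let
\[
g_1=g-\frac1a\int_0^ag^x\,dx\,,\qquad g_2=-\int_0^a\Bigl(1-\frac xa\Bigr)g^x\,dx\,,\qquad f_j=\frac1T\int_0^\infty\ee^{-t/T-\ii\lambda t}\,g_j\circ\Phi_t\,dt\,.
\]
Then $f_1=\mathcal Tf_2$, $|f_1|\lesssim1$, $|f_2|+\|\mathcal Rf_2\|_2\lesssim a$, and $(\cL-\ii\lambda)f_j=(f_j-g_j)/T$. By \eqref{Poincare}, $\|g-\E g-g_1\|_2^2\lesssim1/a$. The spectral theorem gives
\begin{equation}\label{reduce}
\varsigma_g([\lambda-T^{-1},\lambda+T^{-1}])\lesssim a^{-1}+\|f_1\|_2^2\,,\qquad\|f_1\|_2^2=\Real\E[g_1f_1]\,.
\end{equation}

\medskip\noindent\textbf{Step 2: The boosted Liouville equation.}
Fix a real $\varphi_0\in C_c^\infty$ with $\varphi_0(x)=x$ on $[-10,10]$. For
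\begin{equation}\label{vrange}
\kappa^{1/16}R^{-1/2}\le v\le\kappa^{1/32}R^{-1/2}\,,
\end{equation}
let $\varphi=vR\,\varphi_0(\cdot/R)$, $B_v=\ee^{\ii\varphi}$ and $\varpi=\varpi_\varphi$. By \eqref{density}, $\|\varpi-1\|_q\lesssim_q\kappa^{1/32}$. Write $G^v=\varpi\cdot G\circ B_v^{-1}$. Then
\begin{equation}\label{covar}
\av{G^v}=\av\varpi\cdot\av G\circ B_v^{-1}\,,\qquad\av\varpi=(p\circ B_v^{-1})/p\,.
\end{equation}
For $G\in\cyl$, Galilean covariance takes the form
\[
(\cL G)\circ B_v=(\cL-2v\mathcal T-v^2\mathcal R)(G\circ B_v)+\bigl(DG(B_vu),B_v\mathcal Du\bigr)\,.
\]
Here $\mathcal D=-2(\varphi'-v)\partial_x-\varphi''-\ii(\varphi'^2-v^2)$ vanishes on $[-10R,10R]$.

Let $(G_1,G_2,G_3)=(f_1,f_2^v,\varpi)$, $h_j=\av{G_j}$ and $\xi_j=\nabla h_j$. We treat complex quantities as pairs of real ones. For cylindrical $\psi(y)$, we obtain
\begin{equation}\label{weak}
\E(\av{G_j\nu}+\epsilon_j,\nabla\psi)=-\E[s_j\psi]\,,\qquad\E(\av\nu,\nabla\psi)=0\,.
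\end{equation}
Here $s_3=0$ and, with errors in $L^1$,
\[
s_1=\ii\lambda h_1+O(1/T)\,,\qquad s_2=\ii\lambda h_2-2v\av{f_1^v}+O(a/T+av^2)\,.
\]
The vectors $\epsilon_j$ come from $\beta\mathcal Du$. For $r\le2L$, their moments in $H^{-1}$ are $O(\ee^{-7L})$. The moments of $\xi_j$ in $H^1$ are $O(a\ee^{2L})$.

Let $\Theta=\Real(\bar h_1h_2)\chi_*(h_3-2)$. By \eqref{covar}, $|h_2|\lesssim ah_3$. Hence the first and second derivatives $\Theta_j,\Theta_{jk}$ of $\Theta$ in the $h_j$ are $O(a)$. We take $\psi=\Theta_j$ in the first identity of \eqref{weak} and sum over $j$. We then subtract the second identity with $\psi=\sum_jh_j\Theta_j-\Theta$. This gives
\[
\sum_j\E[\Theta_js_j]=-\sum_{j,k}\E\bigl[\Theta_{jk}(\Cov(G_j,\nu)+\epsilon_j,\xi_k)\bigr]\,.
\]
We insert \eqref{nu}. The skew operator $\ii P$ drops out, because $\Theta_{jk}$ is symmetric. By Lemma \ref{lem_cum} and \eqref{Ito}, the terms containing $N$ have average $O(a^3R^{C\eps}/L)$. On the left, the terms containing $\lambda$ cancel. Therefore
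\begin{equation}\label{overlap}
v\,\bigl|\Real\bar\E[\bar h_1\av{f_1^v}\chi_*(h_3-2)]\bigr|\lesssim\kappa\sum_{j,k}\bar\E|\Theta_{jk}(A\xi_j,\xi_k)|+R^{-3/4}\,.
\end{equation}

\medskip\noindent\textbf{Step 3: Estimating the flux.}
We begin with the crude bounds
\begin{equation}\label{crude}
\bar\E\bigl[\mathbf 1_{h_3\le3}\||A|^{1/2}\xi_j\|^2\bigr]\lesssim R^3\,,\qquad\bar\E\|\xi_3\|_{H^{1/2}}^4\lesssim R^4\,.
\end{equation}
For $\xi_3$ we apply \eqref{IBP}, with $D\varpi=\varpi\,(Dj_\varphi-\varphi'^2u)$. By Lemma \ref{lem_op} (i), only the term $\cG\partial_x(\varphi'u)$ needs care. We split $\varphi'u$ at frequency $\ee^{6L}$. The low part consists of $O(L)$ dyadic blocks, each with bounded moments in $H^{1/2}$ by Lemma \ref{lem_mu} (i). The high part is $O(\ee^{-2L})$ in $L^2$, and $\|\cG\|_{H^{-1}\to H^1}\lesssim\ee^{2L}$. This proves the bound for $\xi_3$.

For $\xi_1$, we use Proposition \ref{prop_flux} and $|A|\lesssim AX+K$ with $K=K_0$. Finally, \eqref{covar} gives
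\[
\xi_2=(\av{f_2}\circ B_v^{-1})\,\xi_3+h_3\,B_v(\nabla\av{f_2})\circ B_v^{-1}\,.
\]
The operator $B_v$ is bounded on the domain of $|A|^{1/2}$, and $\E[h_3\,\psi\circ B_v^{-1}]=\E\psi$. Applying Proposition \ref{prop_flux} to a multiple of $f_2$ completes the proof of \eqref{crude}.

The terms of \eqref{overlap} with $j=3$ or $k=3$ are supported on $\{2\le h_3\le3\}$. This event has probability at most $\|\varpi-1\|_q^q\lesssim R^{-100}$ for a large fixed $q$. By \eqref{crude} and H\"older's inequality, these terms are $O(R^{-1})$.

The remaining terms pair $\xi_1$ with $\xi_2$, with coefficient at most $\mathbf 1_{h_3\le3}$. We split at $|A|=R^{10}$. Proposition \ref{prop_flux} with $K=R^{10}$ and \eqref{crude} show that the high part is $O(R^{-1})$. For the low part, we sum Proposition \ref{prop_flux} over dyadic multiples $K\le R^{10}$ of $K_0$:
\[
\bar\E\|A\mathbf 1_{|A|\le R^{10}}\xi_1\|^2\lesssim\frac{K_0^2}L+\frac1\kappa\sum_KK\Bigl(\frac{\kappa^{1/4}}K+\frac1T\Bigr)\lesssim\kappa^{-3/4}\log R\,.
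\]
By \eqref{Ito}, $\bar\E\|\xi_2\|^2\lesssim a^2/L$. Hence the right-hand side of \eqref{overlap} is $\lesssim a\kappa^{1/8}R^{-1/2}\log R$. By \eqref{vrange}, this is $\lesssim\kappa^{1/32}v$.

\medskip\noindent\textbf{Step 4: Conclusion.}
We work in $L^2(\gamma\otimes dr/L)$, with $r\in[L,2L]$, and its real inner product. The maps $\mathbf B_v\psi=\psi\circ B_v^{-1}$ form a unitary group on this space. Put $\Psi[G]=\sqrt p\,\av G$. By \eqref{covar} and $\|h_3-1\|_2\lesssim\kappa^{1/32}$, we have for bounded $G,G'$
\[
(\Psi[G],\mathbf B_v\Psi[G'])=\Real\bar\E\bigl[\overline{\av G}\,\av{G'^v}\bigr]+O(\kappa^{1/32})\,.
\]
The same holds with the factor $\chi_*(h_3-2)$ inserted. Steps 2 and 3 thus show that
\begin{equation}\label{orth}
|(\Psi[f_1],\mathbf B_v\Psi[f_1])|\lesssim\kappa^{1/32}
\end{equation}
in the range \eqref{vrange}. On the other hand, $\|g_1-\av{g_1}\|_2\lesssim R^{-1}$ by \eqref{Poincare}, and $\|g_1\circ B_v-g_1\|_2\lesssim av$. Since $\E[g_1f_1^v]=\E[(g_1\circ B_v)f_1]$, \eqref{reduce} gives
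\[
(\Psi[g_1],\mathbf B_v\Psi[f_1])=\|f_1\|_2^2+O(\kappa^{1/32})\,.
\]
We average this over $v=j\kappa^{1/16}R^{-1/2}$, for integers $1\le j\le\kappa^{-1/32}$. By \eqref{orth}, the average of the vectors $\mathbf B_v\Psi[f_1]$ has norm $O(\kappa^{1/64})$. Hence $\|f_1\|_2^2\lesssim\kappa^{1/64}$, uniformly in $\lambda$. Since $\kappa=T^{-1/4000}$, Theorem \ref{thm_main} follows from \eqref{reduce}. \qed

\begin{proof}[Proof of Corollary \ref{cor_main}]
The first quantity in (i) is $\lesssim\int(1+T|\lambda|)^{-2}d\varsigma_g\lesssim T^{-c}$. The correlation in (i) is the Fourier transform of $\phi\,d\varsigma_g$ for some $\phi$ with $\|\phi\|_{L^2(\varsigma_g)}\le\|g'\|_2$. As in \cite{Str}, its mean square is at most
\[
C\iint(1+T|\lambda-\lambda'|)^{-2}|\phi(\lambda)\phi(\lambda')|\,d\varsigma_g(\lambda)\,d\varsigma_g(\lambda')\,,
\]
and Schur's test gives (i). Weak mixing and (ii) follow by density. In (iii), $f\in\ker\cL^*=\ker\cL$, so $f$ is invariant and hence constant.
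\end{proof}

\appendix
\section{The invariant flow. Proof of Theorem \ref{thm_flow}}\label{app_flow}

\noindent\textbf{Step 1: Truncated flows.}
Let $n$ be large. We expand the real and imaginary parts of $u$ in the inhomogeneous Meyer wavelet basis, and keep the coefficients with scale $2^j\le n$ and position index $|k|\le n^4$. We truncate each of them, by a smooth $1$-Lipschitz function, at height $2^{-5j/6}(C_0\log n)^{1/2}$. Call the result $\mathfrak t(u)$. Then $\|\mathfrak t(u)\|_{C^{1/3}}^2\lesssim\log n$ for every $u$.

Let $E_n$ have the norm $\|(1+x^2/n^2)^{-1}u\|_{H^{-1/4}}$. The derivative of $\mathfrak t$ is diagonal in the wavelet basis, so it is bounded on $E_n$ uniformly in $n$. Write $\mathcal N(u)=Wu$. It follows that $\mathcal N\circ\mathfrak t$ is $C\log n$-Lipschitz on $E_n$. Moreover,
\begin{equation}\label{trunc}
\E\|\mathcal N(u)-\mathcal N(\mathfrak t(u))\|_{E_n}^2\lesssim n^{-1/2}\,.
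\end{equation}
Indeed, by Lemma \ref{lem_mu} (i) and for $C_0$ large, no truncation is active outside an event of probability $n^{-100}$. On each unit interval in $|x|\le n^2$, the discarded part of $u$ has moments $O(n^{-3/4})$ in $H^{-1/4}$. The region $|x|>n^2$ contributes $O(n^{-1})$.

We cut off the symbol of $H_0$ smoothly beyond the frequencies $O(n)$ seen by $\mathfrak t$, and call the result $H_0^n$. Its commutator with the weight is relatively bounded, uniformly in $n$. Hence the flow $\Phi^n_t$ of $-\ii(H_0^nu+\mathcal N(\mathfrak t(u)))$ on $E_n$ is $C^1$, with derivative $O(n^{1/20})$ for $|t|\le t_0$. Here $t_0>0$ does not depend on $n$.

\medskip\noindent\textbf{Step 2: Skew-adjointness.}
Let $G\in\cyl$ have test functions with compact Fourier support, and put $G_t=G\circ\Phi_t^n$. For large $n$, the Fourier support of $DG_t$ lies where $H_0^n=H_0$. Composing $G_t$ with finite wavelet projections shows that $G_t\in\mathrm{Dom}(\cL)$, with $\cL G_t$ given by the usual formula. By \eqref{trunc},
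\[
\|\partial_tG_t-\cL G_t\|_2\lesssim_Gn^{-1/5}\,,\qquad|t|\le t_0\,.
\]
In particular $\|G_t\|_2\to\|G\|_2$ as $n\to\infty$. If $\cL^*f=\pm f$, then also $\E[fG_{\pm t_0}]\to\ee^{t_0}\E[fG]$. Thus $\ee^{t_0}|\E[fG]|\le\|f\|_2\|G\|_2$ for a dense set of $G$, and so $f=0$. Hence $\cL$ is skew-adjoint.

\medskip\noindent\textbf{Step 3: The flow.}
On the circle, the nonlinearity is locally Lipschitz on $L^2$ and the mass is conserved. The periodic flow is therefore global, and it preserves $\mu_n$ by Galerkin approximation, as in \cite{Bou94}. For the stationary periodic solutions, the moments of $u$ in $H^{1/3}_{\rm loc}$ and of $\partial_tu$ in $H^{-2}_{\rm loc}$ are bounded uniformly in $n$. These solutions are thus tight in $C(\R;L^2_{\rm loc})$. A limit point solves \eqref{Hartree} and has law $\mu$ at each time.

For any such solution, $G(u(t))-G(u(0))=\int_0^t\cL G(u(s))\,ds$. This holds on $\cyl$ and, by closure, on $\mathrm{Dom}(\cL)$. It follows that $s\mapsto(\ee^{(t-s)\cL}G)(u(s))$ is constant in $L^2$. Hence $G(u(t))=(\ee^{t\cL}G)(u(0))$. Applied to a countable separating family of functions $G$, this defines $\Phi_t$ and proves the remaining claims. \qed

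\section{Operator estimates}\label{app_op}

\begin{lemma}\label{lem_op}
The following bounds are uniform in $r\ge0$, $\kappa\le1/10$ and large $K$.
\begin{itemize}
\item[(i)] The operators $\cG:H^{\alpha-1}\to H^\alpha$ for $\alpha\in[0,2]$, $\cG\sigma:H^{\alpha-2}\to H^\alpha$ for $\alpha\in[1,2]$, and $\Sigma_0:H^\alpha\to H^\alpha$ for $\alpha\in[0,1]$ are bounded.
\item[(ii)] $\|[A,\cG]\|+\|[A,\Sigma_0]\|+\|[A,[A,\Sigma_0]]\|\lesssim\kappa$.
\item[(iii)] As maps from $H^\alpha$ to $L^2$, the operators $X,X_1$ for $\alpha\in[0,2]$, and $\omega$ for $\alpha\in[0,1]$, have norm $O(K^{-\alpha})$. If $\phi'$ is a Schwartz function, then $\|[\phi(A/K),T]\|\lesssim K^{-1}\|[A,T]\|$ and
\[
[\phi(A/K),T]=K^{-1}\phi'(A/K)[A,T]+O(K^{-2}\|[A,[A,T]]\|)\,.
\]
\item[(iv)] $\sigma(x)\theta_xXe=\omega e'_x+e''_x$, where $\|e'\|\lesssim K^{C\eps-1}\|e\|_\cE$ and $\|e''\|\lesssim K^{C\eps-2}\|e\|_\cE$ in $L^2(I;\cH)$.
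\item[(v)] $\ii[P,X]\ge-C\kappa/K$, and $\|[P,\phi_j(A/K)]\zeta^2\|\lesssim\kappa K$ for $j=1,2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The function $e=\cG\sigma g$ solves $(\beta^2+P-2\ii\kappa A)e=g$. Pairing with $e$ gives $\|\beta e\|^2+\|e\|_{H^1}^2\lesssim|(g,e)|$. This bounds $\cG\sigma:H^{-1}\to H^1$, $\cG:L^2\to H^1$ and $\beta\cG:L^2\to L^2$. By the last bound, $H_0(\beta^2+H_0)^{-1}$ is bounded, and the equation then gives $\cG\sigma:L^2\to H^2$. The bound $\cG:H^{-1}\to L^2$ is immediate. The remaining endpoints follow by commuting $\partial_x$ through the resolvent, since $|\beta'|\le\kappa\beta$. We conclude by interpolation.

(ii) The first two commutators of $A$ with $\beta$ are $O(\kappa)\beta$. Those with $\beta^2+H_0$ are form-bounded by $C\kappa(\beta^2+H_0)$.

(iii) The first claim holds since $|A|^\alpha:H^\alpha\to L^2$ is bounded. The others follow from the Fourier representation of $\phi$ and Duhamel's formula.

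(iv) The group $\ee^{\ii tA}$ is the unitary action of the flow of $\zeta\partial_x$, which moves points by at most $|t|$. Hence $\|\sigma^{1-\eps}(1-\ee^{\ii tA})e\|\lesssim|t|^{1-\eps}\ee^{C|t|}\|e\|_\cE$. Now $\omega^2$ is an average of $1-\ee^{\ii tA/K}$ against an exponentially decaying kernel. So $\|\sigma^{1-\eps}X_1e\|\lesssim K^{\eps-1}\|e\|_\cE$. We write $\theta_xX=\omega\theta_xX_1+[\theta_x,\omega]X_1$, and use $\sigma^\eps\lesssim K^{20\eps}$ on $I$. The commutator gains a further factor $K^{-1}$ by Duhamel's formula, since $[\theta_x,A]$ is a multiplication operator supported near $x$.

(v) We adapt Soffer's computation for the generator of dilations \cite{Sof}. Let $\mathfrak p$ be defined as $A$, with $\sech(\kappa x)$ in place of $\zeta$. Then
\[
P=\mathfrak p^2+A^2+U_0(x)\,,\qquad\|U_0'\|_\infty\lesssim\kappa^3\,,\qquad[A,\mathfrak p]=\ii\kappa\mathfrak p\,.
\]
For $\phi$ bounded and analytic in the strip $|\mathrm{Im}\,a|<1$, it follows that
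\[
[\mathfrak p^2,\phi(A)]=\mathfrak p\,\bigl(\phi(A-\ii\kappa)-\phi(A+\ii\kappa)\bigr)\,\mathfrak p=\bigl(\phi(A-2\ii\kappa)-\phi(A)\bigr)\mathfrak p^2\,.
\]
In particular, such functions of $A$ preserve $H^2$. Write $\tanh((a+\ii\kappa)/K)=\alpha+\ii\alpha'$, so that $0\le\alpha'\le1/K$. Then
\[
\mathrm{Im}\,M(a+\ii\kappa)=\alpha'(3\alpha^2-\alpha'^2+K^{-2})\ge0\,,
\]
and hence $\ii[\mathfrak p^2,X]\ge0$. For the second claim, note that $\mathfrak p^2\zeta^2=\sum_{k\le2}A^kU_{k+1}(x)$ with bounded functions $U_{k+1}$. Moreover, $|\phi_j((a-2\ii\kappa)/K)-\phi_j(a/K)|\lesssim\kappa K^{-1}\ee^{-|a|/K}$. In both claims, the commutator with $U_0$ is bounded by (iii).
\end{proof}

\begin{thebibliography}{99}
\bibitem{AiSt} S. Aida, D. Stroock, \emph{Moment estimates derived from Poincar\'e and logarithmic Sobolev inequalities}, Math. Res. Lett. 1 (1994).
\bibitem{ARS} Z. Ammari, A. Rout, V. Sohinger, \emph{Gibbs measures as local equilibrium KMS states for focusing nonlinear Schr\"odinger equations}, arXiv preprint (2024).
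\bibitem{Amp} D. Ampelogiannis, \emph{Application of the theory of C*-algebras to the emergence of hydrodynamics in quantum many-body systems}, arXiv:2601.08601.
\bibitem{Bou94} J. Bourgain, \emph{Periodic nonlinear Schr\"odinger equation and invariant measures}, Comm. Math. Phys. 166 (1994).
\bibitem{Bou00} J. Bourgain, \emph{Invariant measures for NLS in infinite volume}, Comm. Math. Phys. 210 (2000).
\bibitem{BL} H. Brascamp, E. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems}, J. Funct. Anal. 22 (1976).
\bibitem{BS} B. Bringmann, G. Staffilani, \emph{Invariant Gibbs measures for the one-dimensional quintic nonlinear Schr\"odinger equation in infinite volume}, arXiv:2505.22478.
\bibitem{Doy} B. Doyon, \emph{Hydrodynamic projections and the emergence of linearised Euler equations in one-dimensional isolated systems}, arXiv:2011.00611.
\bibitem{Eld} R. Eldan, \emph{Thin shell implies spectral gap up to polylog via a stochastic localization scheme}, Geom. Funct. Anal. 23 (2013).
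\bibitem{EKPV} L. Escauriaza, C. Kenig, G. Ponce, L. Vega, \emph{Hardy's uncertainty principle, convexity and Schr\"odinger evolutions}, J. Eur. Math. Soc. 10 (2008).
\bibitem{KMV} R. Killip, J. Murphy, M. Vi\c{s}an, \emph{Invariance of white noise for KdV on the line}, Invent. Math. 222 (2020).
\bibitem{LMW} J. Lebowitz, Ph. Mounaix, W.-M. Wang, \emph{Approach to equilibrium for the stochastic NLS}, Comm. Math. Phys. 321 (2013).
\bibitem{LRS} J. Lebowitz, H. Rose, E. Speer, \emph{Statistical mechanics of the nonlinear Schr\"odinger equation}, J. Stat. Phys. 50 (1988).
\bibitem{MPP} C. Marchioro, A. Pellegrinotti, M. Pulvirenti, \emph{Selfadjointness of the Liouville operator for infinite classical systems}, Comm. Math. Phys. 58 (1978).
\bibitem{Mer} M. Merkli, \emph{Positive commutators in non-equilibrium statistical mechanics}, arXiv:math-ph/0410014.
\bibitem{MW} N. Mermin, H. Wagner, \emph{Absence of ferromagnetism or antiferromagnetism in one- or two-dimensional isotropic Heisenberg models}, Phys. Rev. Lett. 17 (1966).
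\bibitem{Mou} E. Mourre, \emph{Absence of singular continuous spectrum for certain self-adjoint operators}, Comm. Math. Phys. 78 (1981).
\bibitem{Sof} A. Soffer, \emph{Monotonic local decay estimates}, arXiv preprint (2011).
\bibitem{Str} R. Strichartz, \emph{Fourier asymptotics of fractal measures}, J. Funct. Anal. 89 (1990).
\bibitem{ZL} L. Zhang, B. Liu, \emph{Mixing of the white noise KdV flow on the line}, arXiv:2612.17147.
\end{thebibliography}
\end{document}
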